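# Almost-linear reconstruction of bounded-degree graphs from betweenness queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A betweenness query to a hidden connected graph asks whether a given vertex lies on a shortest path between two others. We show that $n^{1+o(1)}$ such queries suffice to reconstruct any $n$-vertex connected graph of bounded degree. The previous bound was $\tilde O(n^{3/2})$, and the exponent $1$ is optimal. With the stronger distance oracle, the same algorithm is deterministic and uses $n^{1+o(1)}$ queries. The best previous bound in that model was $n^{4/3+o(1)}$, by a randomized algorithm.

## 1. Introduction

Let $G=(V,E)$ be a hidden connected, unweighted graph with $n$ vertices and shortest-path metric $d$. We know $V$ and an upper bound $\Delta\ge3$ on the maximum degree, and we want to find $E$. A *betweenness query* returns the bit

$$\operatorname{bet}(u,v,w)=\mathbf 1\big[d(u,v)+d(v,w)=d(u,w)\big].$$

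A *distance query* returns $d(u,v)$. Three distance queries simulate one betweenness query.

### Previous results

The following bounds are for constant $\Delta$.

**Betweenness queries.** Abrahamsen, Bodwin, Rotenberg and Stöckel [1] introduced the model and gave a randomized algorithm using $\tilde O(n^{3/2})$ queries. To our knowledge this has not been improved. Counting labelled paths gives a lower bound of $\Omega(n\log n)$.

**Distance queries.** Kannan, Mathieu and Zhou [8] gave a randomized algorithm using $\tilde O(n^{3/2})$ queries. They obtained near-linear bounds, meaning $n^{1+o(1)}$, for verifying a given graph and for reconstruction when the oracle returns entire shortest paths. They asked whether near-linear reconstruction from distances is possible.

Buraczewski and Gawrychowski [5] recently gave a randomized algorithm using $n^{4/3}(\Delta\log n)^{O(\log\log n)}$ distance queries. They also describe an obstacle to recursive methods in the betweenness model: retrieving a distance appears to require retrieving a whole shortest path. For deterministic algorithms, even $\tilde O(n^{3/2})$ was open [9]. The best lower bound is $\Omega(n\log n)$ [4].

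### New results

Logarithms are to base 2.

**Theorem 1.** There is an absolute constant $c$ with the following property. For $n\ge4$ and any integer $k\ge1$, let

$$Q=n^{1+4/k}\cdot\Delta^{c\,2^{24k}\lceil\log\log\Delta\rceil}\cdot(\log n)^{ck}.$$

1. A randomized algorithm reconstructs $G$ from at most $Q$ betweenness queries, with probability at least $1-n^{-2}$.
2. A deterministic algorithm reconstructs $G$ from at most $Q$ distance queries.

Both algorithms run in polynomial time.

**Corollary 2.** If $\Delta\le 2^{\sqrt{\log n}}$, then $n^{1+O(1/\log\log n)}$ queries suffice in both models. If $\log\Delta=o(\log n/\log\log n)$, then $n^{1+o(1)}$ queries suffice.

*Proof.* For the first claim, take $k=\lfloor(\log\log n)/100\rfloor$ for large $n$. The last two factors of $Q$ then have logarithm $O((\log n)^{0.74}\log\log n)$. For the second claim, let $k$ tend to infinity sufficiently slowly. ∎

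This determines the optimal exponent for betweenness reconstruction. It also answers the near-linear question of [8] and the deterministic question in [9]. We do not obtain the stronger bound $n\operatorname{polylog}n$, which remains open in both models.

### The method and its sources

Our separator step resembles the idea that Bastide and Groenland [3], building on [8], use for graphs of bounded treelength: find a vertex on many shortest paths, thicken it into a separator, and recurse. Bounded treelength keeps the relevant shortest paths inside a region that their algorithm controls.

We create such a region by reconstructing a ball outward from its centre. For a set $W$ just beyond the known region, we prove a dichotomy. Either a known vertex lying on many shortest paths to $W$ can be thickened into a cheap separator of $W$, or half of $W$ has small diameter. Here thickening means passing from shortest paths to paths with a small detour.

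Iterating the dichotomy covers the unknown edges by sets of small diameter. Such a cover lets us list small balls cheaply, and we recurse on those balls.

Several other ingredients have known sources. Overlapping threshold cuts with a superlinear potential come from Indyk [7]. Our local search combines the bunches of Thorup and Zwick [10] with the distance penalty of Ekeland's variational principle [6]. Radii are chosen by ball growing [2], and outward reconstruction appears in [4, 9]. Lemma 4 adapts the decomposition of star-shaped sets in [1].

## 2. Notation and two primitives

Write $B(v,t)=\{u:d(v,u)\le t\}$. Diameters of vertex sets are measured in $G$. A vertex is *resolved* once the algorithm has recorded its complete list of neighbours.

Fix $k$ and set

$$K=256^k,\qquad D=\lceil\log\log\Delta\rceil\ge1,\qquad r=K^2D,\qquad A=\Delta^{rK},$$

$$p=1+\frac1k,\qquad \alpha=\Delta^{-r},\qquad\gamma=\frac{\alpha^2}{4k},\qquad s=\frac1{(k+1)r}.$$

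The letter $L$ denotes any factor bounded by $A^{O(1)}(\log n)^{O(k)}$, with absolute implied constants. Its value may change between occurrences. Each of $K$, $\Delta^{2r+1}$, $1/\gamma$ and $s^{-k}$ is such a factor. Since $A=\Delta^{2^{24k}D}$, our goal is to use $n^{1+4/k}L$ queries.

We treat both oracles together. With distance queries, the next two lemmas are trivial and deterministic. With betweenness queries, they use *sampling steps*, each of which fails with probability at most $n^{-5}$, conditionally on the past. No other randomness is used. We assume that no sampling step fails, and account for failures at the end of Section 6.

**Lemma 3.** Suppose we know a walk of length $\ell$ from $x$ to $y$ in $G$. For any vertex $u$, we can compute $d(y,u)-d(x,u)$ exactly with $2\ell$ queries. For $0<\xi<1$, we can estimate it within additive error $\xi\ell$ with $O(\xi^{-2}\log n)$ queries.

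*Proof.* For an edge $vw$,

$$d(w,u)-d(v,u)=\operatorname{bet}(w,v,u)-\operatorname{bet}(v,w,u)\in\{-1,0,1\}.$$

Summing along the walk gives the exact value. For the estimate, sample $O(\xi^{-2}\log n)$ steps of the walk independently and apply Hoeffding's inequality. ∎

**Lemma 4.** Given a vertex $b$, an integer $t\ge0$ and a set $X\supseteq B(b,t)$, we can find $B(b,t)$ and the distances from $b$ to all its vertices with $O(|X|(\Delta+\log n)\log n)$ queries.

The proof for betweenness queries is in Section 7.

## 3. A threshold cut

**Lemma 5.** Let $W$ be a nonempty finite set. Suppose that $\lambda:W\to[0,2r]$ vanishes on at least $\alpha|W|$ elements and has average at least $KD-1$. Then, for some integer $i\ge0$, the sets

$$W'=\{u:\lambda(u)\le 2i+2\},\qquad W''=\{u:\lambda(u)>2i\}$$

satisfy $|W'|^p+|W''|^p\le(1-\gamma)|W|^p$.

*Proof.* Let $a_i$ be the fraction of $W$ on which $\lambda\le2i$, and let $\bar a_i=1-a_i$. Suppose that $a_{i+1}^p+\bar a_i^{\,p}>1-\gamma$ for every $i$. Since $z^p\le z$ on $[0,1]$, we obtain

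$$a_i<a_{i+1}^p+\gamma,\qquad \bar a_{i+1}<\bar a_i^{\,p}+\gamma. \tag{1}$$

Put $q=1+1/(2k)$. For $z\in[\alpha,1/2]$,

$$z^q-z^p=z^q\big(1-z^{1/(2k)}\big)\ge\alpha^2\big(1-2^{-1/(2k)}\big)\ge\gamma. \tag{2}$$

Put $m=36k^2D$. Since $q^{2k}\ge2$, we have

$$q^m\ge2^{18kD}\ge2^{16k+2D}\ge r\log\Delta,$$

and hence $2^{-q^m}\le\alpha$.

If $a_m\le1/2$, then $a_0,\dots,a_m\in[\alpha,1/2]$. By (1) and (2), $a_i<a_{i+1}^q$ for $i<m$. This gives $a_0<2^{-q^m}\le\alpha$, a contradiction. So $\bar a_m<1/2$.

If $\bar a_{2m}\ge\alpha$, then $\bar a_m,\dots,\bar a_{2m}\in[\alpha,1/2]$. By (1) and (2), $\bar a_{i+1}<\bar a_i^{\,q}$ for $m\le i<2m$. This gives $\bar a_{2m}<2^{-q^m}\le\alpha$, again a contradiction.

Thus $\bar a_{2m}<\alpha$, and the average of $\lambda$ is at most

$$4m+2r\alpha\le144k^2D+1<KD-1.$$

This contradicts the hypothesis. ∎

## 4. Finding an approximate local minimum

We will need an approximate local minimum of an unknown Lipschitz function on a known graph. Walking downhill may take too many steps. The following deterministic procedure is faster.

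**Lemma 6.** Let $H$ be a known connected graph with at most $n$ vertices, maximum degree at most $\Delta$, and metric $\rho$. Let $\Phi:V(H)\to\mathbb R$ be an unknown $2$-Lipschitz function. Suppose that a *probe* of $(x,y)$ returns $\Phi(y)-\Phi(x)$ with error at most $s\rho(x,y)/4$.

Given $o\in V(H)$, we can use $n^{2/k}L$ probes to find a vertex $x$ such that

$$\Phi(x)\le\Phi(o),\qquad\text{and}\qquad \Phi(y)\ge\Phi(x)-1\ \text{ whenever }\rho(x,y)\le r.$$

*Proof.* Let $n_j=\Delta^{2r+1}n^{j/k}$. Every ball of radius $2r$ in $H$ has at most $n_0$ vertices.

For $0\le j\le k$ we construct a procedure $\mathrm{Search}_j(S,\Psi,x_0)$. Its input satisfies:

- $x_0\in S\subseteq V(H)$ and $|S|\le n_j$;
- $\Psi-\Phi$ is known, so we can probe $\Psi$;
- $\Psi$ is $(2+(k-j)s)$-Lipschitz, and in particular $3$-Lipschitz.

It returns $x\in S$ with $\Psi(x)\le\Psi(x_0)$ and

$$\Psi(y)\ge\Psi(x)-(j+1)s\,\rho(x,y)\quad\text{for all }y\in S\text{ with }\rho(x,y)\le r. \tag{3}$$

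Since $(k+1)sr=1$, the output of $\mathrm{Search}_k(V(H),\Phi,o)$ is the required vertex.

**Descent on a set.** Let $Z$ be a set containing $x_0$, and start at $x_0$. At the current vertex $x$, probe $(x,z)$ for every $z\in Z$. If some answer is less than $-s\rho(x,z)/4$, move to that $z$ and repeat.

Each move strictly decreases $\Psi$. So after at most $|Z|^2$ probes we stop at a vertex $x_1$ with $\Psi(x_1)\le\Psi(x_0)$ and

$$\Psi(z)\ge\Psi(x_1)-\tfrac s2\rho(x_1,z)\quad\text{for all }z\in Z. \tag{4}$$

Taking $Z=S$ gives $\mathrm{Search}_0$.

**The procedure for $j\ge1$.** If $|S|\le n_{j-1}$, use $\mathrm{Search}_{j-1}$. Otherwise, for each $x\in S$ consider a set of $\lceil n_{j-1}\rceil$ vertices of $S$ nearest to $x$. Each of these sets contains at least an $n^{-1/k}$ fraction of $S$. The greedy algorithm therefore finds a set $Z\subseteq S$ of size $O(n^{1/k}\log n)$ that meets all of them. This uses no probes.

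Add $x_0$ to $Z$ and run descent on $Z$ to obtain $x_1$. For $x\in S$, define

$$\ell_x=\max\{2r,\rho(x,Z)-1\},\qquad S_x=\{y\in S:\rho(x,y)\le\ell_x\}.$$

Then $|S_x|\le n_{j-1}$ and $\rho(x,Z)\le2\ell_x$.

Starting at $x=x_1$, repeatedly compute

$$y=\mathrm{Search}_{j-1}\big(S_x,\ \Psi+s\rho(x,\cdot),\ x\big).$$

By induction,

$$\Psi(y)\le\Psi(x)-s\rho(x,y). \tag{5}$$

If $\rho(x,y)\le\ell_x-r$, return $y$. In this case $S_x$ contains every vertex of $S$ within distance $r$ of $y$. The added function $s\rho(x,\cdot)$ is $s$-Lipschitz, so guarantee (3) for $j-1$ implies guarantee (3) for $j$ at the vertex $y$.

Otherwise, *move* from $x$ to $y$ and repeat. This move has length $\rho(x,y)>\ell_x-r\ge\ell_x/2$.

**The number of moves.** Let $\Lambda$ be the total length of the moves from $x_1$ to the current vertex $x$. Then $\rho(x_1,x)\le\Lambda$, and (5) gives $\Psi(x)\le\Psi(x_1)-s\Lambda$.

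Let $z\in Z$ be nearest to $x$, and put $e=\rho(x,z)$. By (4),

$$\Psi(x_1)-\tfrac s2(\Lambda+e)\le\Psi(z)\le\Psi(x)+3e\le\Psi(x_1)-s\Lambda+3e.$$

Hence $e\ge s\Lambda/8$. The next move, if there is one, has length at least $\ell_x/2\ge e/4\ge s\Lambda/32$.

So $\Lambda\ge1$ after the first move, and each later move multiplies $\Lambda$ by at least $1+s/32$. On the other hand, $s\Lambda\le\Psi(x_1)-\Psi(x)\le3n$. There are therefore $O(s^{-1}\log(n/s))$ moves.

The maximum number $T_j$ of probes satisfies $T_0\le n_0^2$ and

$$T_j\le O(n^{2/k}\log^2n)+O\big(s^{-1}\log(n/s)\big)\,T_{j-1}.$$

Thus $T_k\le n^{2/k}L$. ∎

## 5. Covering unknown edges by sets of small diameter

**Lemma 7.** Let $o\in V$, let $h\ge0$ be an integer, and let $t\ge\max\{r,h/K\}$. Suppose every vertex at distance less than $h$ from $o$ is resolved. Let $U$ be a set of vertices whose distances from $o$ are known and lie in $[h,h+t]$.

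With $|U|\,n^{3/k}L$ queries we can find a family of subsets of $U$, called *cells*, such that:

- every edge of $G[U]$ has both ends in some cell;
- every cell has diameter at most $22t$.

*Proof.* Let $H$ be the graph on $B(o,h)$ consisting of all edges with an end at distance less than $h$ from $o$. This graph is known and connected. Its metric $\rho$ satisfies $\rho\ge d$ and $\rho(o,\cdot)=d(o,\cdot)$.

We maintain a list of *active* sets, initially just $U$, and discard empty sets. The invariant is that every edge of $G[U]$ lies within a cell or an active set.

To process an active set $W$, define on $V(H)$

$$F(x)=\frac1{|W|}\sum_{u\in W}d(x,u),\qquad \Phi(x)=F(x)+\Big(1-\frac1K\Big)d(o,x).$$

The function $\Phi$ is $2$-Lipschitz with respect to $\rho$. To probe $(x,y)$, apply Lemma 3 with $\xi=s/4$ to a shortest $x$–$y$ path in $H$, once for each $u\in W$. This costs $|W|L$ queries.

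By Lemma 6, with $|W|n^{2/k}L$ queries we find $x$ such that

$$\Phi(x)\le\Phi(o)\le h+t,\qquad \Phi(y)\ge\Phi(x)-1\ \text{ whenever }\rho(x,y)\le r. \tag{6}$$

**Case 1: $d(o,x)\le h-r$.** Every $u\in W$ has $d(x,u)\ge r$. The first $r$ edges of a shortest $x$–$u$ path lie in $H$, because each starts at distance less than $h$ from $o$.

At most $\Delta^r$ vertices $y$ have $\rho(x,y)=r$. One of them therefore lies on shortest paths from $x$ to at least $\alpha|W|$ vertices of $W$. We find such a $y$ by computing $d(y,u)-d(x,u)$ exactly for all candidates $y$ and all $u\in W$. By Lemma 3 this costs at most $2r\Delta^r|W|$ queries.

Define the detour

$$\lambda(u)=r+d(y,u)-d(x,u)\in[0,2r].$$

It vanishes on at least $\alpha|W|$ vertices. By (6), its average is

$$r+F(y)-F(x)\ge r-1-\Big(1-\frac1K\Big)r=KD-1.$$

Replace $W$ by the sets $W'$ and $W''$ from Lemma 5. The values of $\lambda$ at adjacent vertices differ by at most $2$. So an edge of $G[W]$ with an end satisfying $\lambda\le2i$ lies within $W'$, and every other edge of $G[W]$ lies within $W''$. The invariant is preserved.

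**Case 2: $d(o,x)>h-r$.** By (6),

$$F(x)\le h+t-\Big(1-\frac1K\Big)(h-r)\le t+\frac hK+r\le3t.$$

Hence at least half of $W$ lies in $B(x,6t)$.

We know $d(o,u)$ for every $u\in W$, and we know an $o$–$x$ path of length at most $h$. Lemma 3 with $\xi=1/K$ therefore gives estimates $e(u)$ with $|e(u)-d(x,u)|\le t$, using $|W|L$ queries. Set

$$W_0=\{u\in W:e(u)\le7t\},\qquad C=\{u\in W:e(u)\le10t\}.$$

Output $C$ as a cell and replace $W$ by $W\setminus W_0$.

We have $|W_0|\ge|W|/2$. Also $C\subseteq B(x,11t)$, so $C$ has diameter at most $22t$. If an edge of $G[W]$ meets $W_0$, both its ends lie in $B(x,8t+1)$ and hence in $C$. The invariant is preserved.

**Cost.** In both cases, processing $W$ decreases the sum of the $p$-th powers of the sizes of the active sets by at least $\gamma|W|^p\ge\gamma|W|$. So the process terminates, and the processed sets have total size at most

$$|U|^p/\gamma\le|U|\,n^{1/k}/\gamma.$$

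Each processed set $W$ costs $|W|n^{2/k}L$ queries, which gives the stated bound. ∎

## 6. The reconstruction algorithm

We define a recursive procedure $\mathrm{Resolve}(o,R)$, where $R\ge1$ is a power of $256$.

- **On entry,** $o$ is unresolved, and we know $B(o,2R)$ and the distances from $o$ to its vertices.
- **On exit,** every vertex of $B(o,R)$ is resolved.

The record of resolved vertices is shared by all calls.

To reconstruct $G$, choose any vertex $o$ and let $R$ be the least power of $256$ that is at least $n$. Apply Lemma 4 with $X=V$, and call $\mathrm{Resolve}(o,R)$.

### Small radius: $R<rK$

Here $|B(o,2R)|\le\Delta^{2R+1}\le A^2$. All neighbours of a vertex $v\in B(o,R)$ lie in $B(o,2R)$. Thus a vertex $u\in B(o,2R)\setminus\{v\}$ is adjacent to $v$ exactly when no third vertex of $B(o,2R)$ lies between them.

Testing all triples resolves $B(o,R)$. It uses $O(|B(o,2R)|^3)\le|B(o,2R)|\,L$ queries.

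### Large radius: $R\ge rK$

For $0\le j<k$, let $t_j=256^jR/K$. These are powers of $256$, and $r\le t_j\le R/256$. As long as $B(o,R)$ contains an unresolved vertex, perform a *round* consisting of the following two steps.

**Step 1: build approximate graphs.** Let $h$ be the least distance from $o$ to an unresolved vertex. This value stays fixed during the round. For each $j$, apply Lemma 7 with $t=3t_j$ to

$$U_j=\{u:h\le d(o,u)\le h+3t_j\}\subseteq B(o,2R).$$

Its hypotheses hold because $t_j\ge R/K\ge\max\{r,h/K\}$.

Define a graph $\Gamma_j$ on $Y_j=B(o,h+3t_j)$. Its edges are all pairs lying in a common cell, together with all edges of $G$ having an end at distance less than $h$ from $o$. Then $\Gamma_j$ is known, and

$$G[Y_j]\subseteq\Gamma_j,\qquad d(u,v)\le66t_j\ \text{ for every edge }uv\text{ of }\Gamma_j. \tag{7}$$

**Step 2: advance by $t_0$.** While some unresolved vertex is within distance $\min\{R,h+t_0\}$ of $o$, let $b$ be an unresolved vertex closest to $o$ and do the following.

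All vertices closer to $o$ than $b$ are resolved, so we know a shortest $o$–$b$ path. Its length is at most $R$. By Lemma 3, for any $u\in B(o,2R)$ we can estimate $d(b,u)$ within error $R/K=t_0$, using $L$ queries.

For a given $j$, explore $\Gamma_j$ from $b$ as follows. When a vertex $u$ is first reached, estimate $d(b,u)$. Continue to its $\Gamma_j$-neighbours exactly when the estimate is at most $3t_j$. Let $X_j$ be the set of reached vertices. The exploration costs $|X_j|L$ queries, and

$$B(b,2t_j)\subseteq X_j\subseteq B(b,70t_j). \tag{8}$$

For the first inclusion, note that $B(b,2t_j)\subseteq Y_j$ and that estimates for vertices of this ball are at most $3t_j$. By (7), the exploration follows every shortest path from $b$ within this ball. For the second inclusion, the exploration continues only from vertices of $B(b,4t_j)$, and (7) bounds the length of the last step by $66t_j$.

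Put $X_{-1}=\{b\}$. Compute $X_0,X_1,\dots$ in order, stopping at the first $j$ for which

$$|X_j|\le n^{1/k}|X_{j-1}|.$$

Some $j<k$ satisfies this, since otherwise $|X_{k-1}|>n$. By (8), all the earlier sets lie in $B(b,t_j/2)\subseteq X_j$. So the explorations cost $|X_j|L$ queries in total, and

$$|X_j|\le n^{1/k}\,|B(b,t_j/2)|. \tag{9}$$

Apply Lemma 4 to $X_j$ to obtain $B(b,2t_j)$ with its exact distances from $b$. Then call $\mathrm{Resolve}(b,t_j)$.

### Correctness

Each recursive call satisfies the entry conditions and has a smaller radius. By induction on the radius, it terminates and resolves $b$. Hence Step 2 terminates.

Between consecutive rounds, $h$ increases by more than $t_0=R/K$. So after at most $K+1$ rounds, every vertex of $B(o,R)$ is resolved.

### Number of queries

Give the initial call *weight* $n$. Give every other call weight $|X_j|$, where $X_j$ is the set from which its ball was extracted. The weight of a call $\mathrm{Resolve}(o,R)$ is at least $|B(o,2R)|$.

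Charge to each call:

- the explorations and the application of Lemma 4 that prepared it;
- its own exhaustive search, or its own at most $k(K+1)$ applications of Lemma 7.

Every query is charged to some call, and a call of weight $w$ is charged at most $w\,n^{3/k}L$ queries.

Now consider all non-initial calls with a fixed radius $t$, anywhere in the recursion. Radii strictly decrease along the recursion, so each of these calls finishes before the next begins. A finished call has resolved the ball of radius $t$ about its centre, while a new call has an unresolved centre. The centres are therefore at pairwise distance greater than $t$, and the balls of radius $t/2$ about them are disjoint.

By (9), these calls have total weight at most $n^{1+1/k}$. There are $O(\log n)$ possible radii. The total number of queries is therefore at most

$$O(n^{1+1/k}\log n)\cdot n^{3/k}L=n^{1+4/k}L,$$

which is at most $Q$ for a suitable absolute constant $c$.

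### Failure probability and running time

If $Q\ge n^3$, we simply ask all possible queries. Assume $Q<n^3$.

All parameters are then polynomially bounded. The computation consists of polynomially many graph searches, greedy hitting-set computations and arithmetic operations. The threshold in Lemma 5 can be chosen using approximate arithmetic, at the harmless cost of replacing $\gamma$ by $\gamma/2$.

With distance queries there are no sampling steps, so the algorithm is deterministic. With betweenness queries, a run without failures has at most $Q<n^3$ sampling steps, since each makes a query. The probability that a first failure occurs is thus at most $n^3\cdot n^{-5}=n^{-2}$. We abort any run that exceeds the query or time bound.

This proves Theorem 1, subject to Lemma 4.

## 7. Proof of Lemma 4 for betweenness queries

Write $u\preceq v$ if $\operatorname{bet}(b,u,v)=1$. By the triangle inequality, this is a partial order with least element $b$. Call $d(b,u)$ the *level* of $u$. Levels strictly increase along chains. Moreover,

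$$\text{if }u\prec v,\text{ then }u\text{ has a neighbour }w,\text{ one level higher, with }u\prec w\preceq v. \tag{10}$$

Indeed, take the second vertex of a shortest $u$–$v$ path.

A *task* is a pair $(a,S)$, where $a$ has known level at most $t$, and $S\subseteq X$ consists of vertices strictly above $a$. We require the following closure property:

$$\text{if }a\prec w\preceq u\text{ for some }u\in S,\text{ and }d(b,w)\le t,\text{ then }w\in S. \tag{11}$$

The goal of the task is to identify the vertices of $S\cap B(b,t)$ and their levels. The initial task is $(b,X\setminus\{b\})$, which satisfies (11) because $X\supseteq B(b,t)$.

If $S$ is empty or $a$ has level $t$, there is nothing to do. Otherwise we proceed in four steps.

**Find vertices on many shortest paths.** Sample $O(\log n)$ elements of $S$ independently and uniformly. Call $w\in S$ *heavy* if $w\preceq u$ for at least half of the sampled vertices $u$. The heavy vertices form a downward-closed subset of $S$.

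By Hoeffding's inequality and a union bound, with probability at least $1-n^{-5}$ the set $\{u\in S:w\preceq u\}$ has size at least $|S|/3$ for every heavy $w$, and at most $2|S|/3$ for every other $w\in S$.

**Build a chain.** Find an inclusion-maximal chain consisting of $a$ and heavy vertices. To do so, consider each heavy vertex once and insert it by binary search if possible. A rejected vertex is incomparable with a vertex that stays in the chain, so the result is maximal.

By (10), (11) and maximality, whenever a chain vertex of level less than $t$ has a successor, that successor is exactly one level higher. Truncate the chain at level $t$ if it reaches that level. We obtain a chain $a=a_0\prec\dots\prec a_\ell$ whose levels are all known.

**Split along the chain.** For each $u\in S$ outside this chain, use binary search to find the largest $i$ with $a_i\prec u$, and put $u$ in $S_i$.

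Each pair $(a_i,S_i)$ satisfies (11). To see this, suppose $a_i\prec w\preceq u\in S_i$ and $d(b,w)\le t$. Then $w\in S$. If $i<\ell$, we cannot have $a_{i+1}\preceq w$, since that would give $a_{i+1}\preceq u$. Hence $w\in S_i$.

For $i<\ell$, create the task $(a_i,S_i)$. The set $S_i$ avoids the heavy vertex $a_\ell$ and everything above it, so $|S_i|\le2|S|/3$.

**Split the last part.** If $a_\ell$ has level $t$, discard $S_\ell$. Otherwise the chain was not truncated, so by maximality $S_\ell$ contains no heavy vertex. Repeat the following until nothing remains of $S_\ell$:

1. Find a minimal remaining vertex $v$ by a linear scan.
2. Let $S^v$ be the set of remaining vertices strictly above $v$.
3. Create the task $(v,S^v)$, and remove $\{v\}\cup S^v$.

The remaining set is always downward closed in $S_\ell$. Consequently $(v,S^v)$ satisfies (11), and $v$ is minimal in $S_\ell$. By (10) and (11), $v$ is a neighbour of $a_\ell$ one level higher. So its level is known, and there are at most $\Delta$ repetitions. Since $v$ is not heavy, $|S^v|\le2|S|/3$.

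**Cost.** Processing $(a,S)$ takes $O(|S|(\Delta+\log n))$ queries. Every vertex of $S$ is assigned its level, discarded as lying outside $B(b,t)$, or passed to exactly one new task. Each new task has size at most $2|S|/3$. The recursion therefore has depth $O(\log n)$, and the total cost is $O(|X|(\Delta+\log n)\log n)$. ∎

## References

1. M. Abrahamsen, G. Bodwin, E. Rotenberg and M. Stöckel. Graph reconstruction with a betweenness oracle. *STACS 2016*, LIPIcs 47, 5:1–5:14.
2. B. Awerbuch. Complexity of network synchronization. *Journal of the ACM* 32, 1985.
3. P. Bastide and C. Groenland. Quasi-linear distance query reconstruction for graphs of bounded treelength. arXiv:2410.12594.
4. P. Bastide and C. Groenland. Tight distance query reconstruction for trees and graphs without long induced cycles. arXiv:2306.05979.
5. A. Buraczewski and P. Gawrychowski. Better bounds for graph reconstruction. arXiv:2611.12619.
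6. I. Ekeland. On the variational principle. *Journal of Mathematical Analysis and Applications* 47, 1974.
7. P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. *Journal of Computer and System Sciences* 63, 2001.
8. S. Kannan, C. Mathieu and H. Zhou. Graph reconstruction and verification. *ACM Transactions on Algorithms* 14, 2018. Preliminary versions: arXiv:1304.6588 (Mathieu and Zhou) and arXiv:1402.4037.
9. C. Kaudan and A. Nayyeri. Reconstructing bounded treelength graphs with linearithmic shortest path distance queries. arXiv:2603.10432.
10. M. Thorup and U. Zwick. Approximate distance oracles. *Journal of the ACM* 52, 2005.
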